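\documentclass[11pt]{article}
\usepackage{amssymb,latexsym,amsfonts,amsmath}

\newcommand{\demo}{\noindent{\it Proof. }}
\newcommand{\qed}{\hfill$\Box$\bigskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\Per}{\mathrm{Per}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Free-by-cyclic groups and one-relator groups\\ are not determined by their finite quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M_{\phi}=F_n\rtimes_{\phi}\Z$ be the mapping torus of an automorphism of a free group of rank $n$. For $n=2$, such groups are known to be distinguished from each other by their finite quotients. We show that this fails for every $n\geqslant 3$: there are $2^{\lfloor n/3\rfloor}$ pairwise non-isomorphic groups $F_n\rtimes\Z$ with the same profinite completion. The same method gives arbitrarily large families of pairwise non-isomorphic, residually finite, two-generator one-relator groups with the same profinite completion.
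\end{abstract}

\section{Introduction}

Let $F_n$ be a free group of finite rank $n$, with automorphisms written on the right. The mapping torus of $\phi\in Aut(F_n)$ is the group
$$
M_{\phi}=\langle F_n,\,t \mid t^{-1}ft=f\phi \,\,\, (f\in F_n)\rangle ,
$$
and the groups of this form are called \emph{free-by-cyclic}. They are residually finite, and it has been an open problem whether two of them with the same finite quotients (equivalently, with isomorphic profinite completions) must be isomorphic. Our purpose is to answer this in the negative, in all ranks where it was open. We also answer in the negative the corresponding question for residually finite one-relator groups.

We keep lower case Greek letters $\alpha,\beta,\phi,\psi$ for automorphisms of free groups, and use $\Theta$ for maps between the larger groups or their completions. The automorphism of $F_r*F_s$ acting as $\phi$ on the first factor and as $\psi$ on the second is written $\phi*\psi$. A \emph{fibre} of a group $G$ is a finitely generated free normal subgroup with infinite cyclic quotient. We write $\widehat{G}$ for the profinite completion of $G$, $b_1(G)$ for its first Betti number, $C_G(X)$ for the centraliser of $X$ in $G$, and $C_m$ for the cyclic group of order $m$.

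The problem goes back to the work of Bridson and Reid~\cite{BR} on the figure-eight knot (see also the survey~\cite{Br}), and all the previous results we know of point towards rigidity. Bridson and Reid showed that, among free-by-cyclic groups with $b_1=1$, the finite quotients determine the rank of the fibre. Bridson, Reid and Wilton~\cite{BRW} proved that the groups $F_2\rtimes\Z$ are distinguished from each other by their completions; in smaller rank the abelianisation is enough. Hughes and Kudlinska~\cite{HK} proved that a generic free-by-cyclic group shares its completion with at most finitely many others. Bridson and Piwek~\cite{BP} proved that one with non-trivial centre shares it with no other, and a hyperbolic group with this property was found in~\cite{AHLP}. For residually finite one-relator groups the question is older. There, positive answers were obtained by Moldavanski and Sibyakova~\cite{MS} for the soluble Baumslag--Solitar groups, and in~\cite{BP} for the groups with centre.

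A related result is the computation of $Out(M_{\phi})$ in rank 2 by Bogopolski, Martino and Ventura~\cite{BMV}. They show that, when the fibre is canonical, isomorphisms of mapping tori come from conjugacies between the automorphisms. In their hardest case, $a\phi=ab^k$, $b\phi=b$, the fibre is not canonical. They control an arbitrary automorphism of $M_\phi$ by following the commuting pair $b,t$ and using the fixed subgroup of $\phi$. What is left, up to finite index, is the twist $a\mapsto ta$, which moves the fibre \cite[Proposition~4.4]{BMV}. Both halves of this idea have analogues here. The first resembles our isomorphism invariant in arbitrary rank, namely a finite list of subgroups $\Z^2$ with distinguished directions. The second resembles our twist, which is allowed to have profinite exponents. It can then change the invariant, while still being an isomorphism between the completions.

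Section~\ref{general} introduces the invariant and proves that it is finite for every mapping torus. Section~\ref{back} collects standard facts on trees and completions. Sections~\ref{fbc} and~\ref{onerel} contain, respectively, the proofs of the following two theorems.

\begin{thm}\label{main}
For an even integer $l\geqslant 4$, consider the automorphisms of $F_3=\langle a,b,c\rangle$ given by
$$
\begin{array}{llll}
\alpha_l\colon & a\mapsto b^{2l}a^{-1}, & b\mapsto c, & c\mapsto b,\\[2pt]
\beta_l\colon & a\mapsto (cb)^{l}a^{-1}, & b\mapsto c, & c\mapsto b.
\end{array}
$$
Fix $r\geqslant 0$, an arbitrary $\phi\in Aut(F_r)$, and even integers $4\leqslant l_1<\cdots<l_k$, where $k\geqslant 1$. Let $\psi$ run over the $2^k$ automorphisms $\phi*\psi_1*\cdots*\psi_k$ of $F_{r+3k}$ with $\psi_i\in\{\alpha_{l_i},\beta_{l_i}\}$. Then,
\begin{itemize}
\item[i)] all the groups $M_{\psi}$ have isomorphic profinite completions,
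\item[ii)] no two of the groups $M_{\psi}$ are isomorphic.
\end{itemize}
In particular, for every $n\geqslant 3$ there are $2^{\lfloor n/3\rfloor}$ pairwise non-isomorphic groups $F_n\rtimes\Z$ with the same finite quotients.
\end{thm}

\begin{thm}\label{main2}
For coprime integers $m\geqslant 3$ and $q$, let
$$
L_{m,q}=\langle x,y,z \mid x^m=y^m,\,\, z^2=x^qy^{-q}\rangle .
$$
\begin{itemize}
\item[i)] $L_{m,q}$ is residually finite, and it has a presentation with two generators and one relator.
\item[ii)] The profinite completion of $L_{m,q}$ depends only on $m$.
\item[iii)] $L_{m,q}\cong L_{m,q'}$ if and only if $q'\equiv\pm q \pmod m$.
\end{itemize}
In particular, for every odd prime $m$ there are $(m-1)/2$ pairwise non-isomorphic residually finite one-relator groups with the same finite quotients.
\end{thm}

By~\cite{BRW}, the bound $n\geqslant 3$ in Theorem~\ref{main} is best possible. Since $\phi$ is arbitrary, every free-by-cyclic group embeds in a counterexample, and there are counterexamples with exponentially growing automorphisms in every rank $n\geqslant 5$.

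The groups $M_{\alpha_l}$, $M_{\beta_l}$ and $L_{m,q}$ are fundamental groups of graph manifolds with boundary, although we shall not use this. The closest earlier constructions belong to that setting. Raising a generator to an exponent which is invertible only in finite quotients is a classical device, see Baumslag~\cite{Ba}. Hempel~\cite{He} applied it to Seifert manifolds, and Wilkes~\cite{W1} obtained non-rigid closed graph manifolds by rescaling the Seifert fibres of adjacent pieces by different units. Our profinite isomorphisms are of this last kind. Note, however, that closed graph manifolds which fibre over the circle are distinguished by their completions~\cite{W2}.

The groups in Theorem~\ref{main} are assembled from the groups
$$
G(p,q)=\langle t,v,x \mid [t^2,v]=1,\,\, x^2=t^{2q}v^p\rangle ,
$$
where $p\geqslant 2$ and $q$ are coprime. These have $b_1=2$, and they show that the result of Bridson and Reid on the rank of the fibre does not extend beyond $b_1=1$, even if one asks only for the smallest rank of a fibre.

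\begin{cor}\label{rank}
For every $d\geqslant 1$, some group $F_3\rtimes\Z$ has the same finite quotients as $d$ pairwise non-isomorphic free-by-cyclic groups, none of which has a fibre of rank at most $d$.
\end{cor}

\demo Take a prime $p>4d^2+1$. For $0<q<p$, Proposition~\ref{fibres} below, applied to $t\mapsto 1$, $v\mapsto 0$, $x\mapsto q$, shows that $G(p,q)$ has a fibre of rank $q+2$. In particular, $G(p,1)$ is of the form $F_3\rtimes\Z$. All these groups have the same completion, by Proposition~\ref{twist}.

Now let $d<q,q'\leqslant 2d$. Then $1<qq'<p-1$ and $q+q'<p$, so $q'\equiv\pm q^{\pm1}\pmod p$ only when $q=q'$. By Proposition~\ref{list} and Lemma~\ref{lens}, these $d$ values of $q$ give non-isomorphic groups. Finally, suppose that the kernel of an epimorphism $\chi\colon G(p,q)\to\Z$ is a fibre of rank at most $d$. By Proposition~\ref{fibres}, $0<|\chi(t)|,|\chi(x)|<d$, and hence $0<|\chi(x)-q\chi(t)|<p$. This contradicts the relation $2(\chi(x)-q\chi(t))=p\chi(v)$. \qed

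\begin{rmk}
\emph{All our groups contain $\Z^2$, and all our free-by-cyclic examples have $b_1\geqslant 2$. We make no claim about hyperbolic groups, or about free-by-cyclic groups with $b_1=1$.}
\end{rmk}

We end the introduction with the smallest examples. For Theorem~\ref{main} they are the mapping tori of
$$
\alpha_4\colon\, a\mapsto b^8a^{-1},\,\, b\leftrightarrow c
\qquad\text{and}\qquad
\beta_4\colon\, a\mapsto (cb)^4a^{-1},\,\, b\leftrightarrow c,
$$
which are $G(8,1)$ and $G(8,-3)$ by Lemma~\ref{pres}. For this pair, part (ii) can be checked independently by the argument of \cite[Corollary~1.2]{BMV}. In both groups, every homomorphism $\chi$ to $\Z$ satisfies $\chi(x)\equiv\chi(t)\pmod 4$. So, by Proposition~\ref{fibres}, each group has only one fibre of rank 3. An isomorphism would then make $\alpha_4$ conjugate to $\beta_4^{\pm1}$ in $Out(F_3)$. But $a\alpha_4^2=c^8ab^{-8}$ and $a\beta_4^2=(bc)^4a(cb)^{-4}$, so on the abelianisation of $F_3$ the first has infinite order and the second has order 2.

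For Theorem~\ref{main2} the smallest pair is $L_{5,1}$, $L_{5,2}$. Writing $z_i=x^izx^{-i}$, these groups are isomorphic to
$$
\langle x,z \mid z_0^2z_1^2z_2^2z_3^2z_4^2\rangle
\qquad\text{and}\qquad
\langle x,z \mid z_3^2z_1^2z_4^2z_2^2z_0^2\rangle .
$$

\section{Results for arbitrary mapping tori}\label{general}

We begin with the invariant. Its definition does not mention any fibre.

\begin{defn}
\emph{Let $G$ be a group. An element $g\neq 1$ is \emph{singular} if $C_G(g)$ contains a non-abelian free group. A \emph{torus} of $G$ is a subgroup $A\cong\Z^2$ with $C_G(A)=A$. It is \emph{branched} if it contains two singular elements of $G$ generating a non-cyclic subgroup. The \emph{pattern} of $A$ is the isomorphism class of the pair $(A,\Sigma)$, where $\Sigma$ is the set of singular elements of $G$ lying in $A$. We denote by $\mathcal{T}(G)$ the unordered list of the patterns of the branched tori of $G$, with one entry for each conjugacy class.}
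\end{defn}

Isomorphic groups have the same list, multiplicities included. We shall want to cancel common entries from two such lists, so we need to know that they are finite. Branched tori are closely related to the axes of an outer automorphism in train track theory (compare~\cite{FH}). We deduce their finiteness directly from the following three known facts.

\begin{thm}\label{known}
Let $F$ be a free group of finite rank $n\geqslant 2$.
\begin{itemize}
\item[i)] {\rm (Bestvina--Handel \cite[Section~6]{BH}; see also~\cite{GJLL})} The fixed subgroup of an automorphism of $F$ has rank at most $n$. The non-cyclic fixed subgroups of the automorphisms in a given outer class fall into at most $n-1$ conjugacy classes.
\item[ii)] {\rm (Takahasi~\cite{T})} An ascending chain of subgroups of $F$ of bounded rank is eventually constant.
\item[iii)] {\rm (See~\cite{N})} If $H,K\leqslant F$ are finitely generated, there are only finitely many double cosets $HfK$ with $H\cap fKf^{-1}\neq 1$.
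\end{itemize}
\end{thm}

\begin{lem}\label{cent}
Let $F$ be a fibre of a group $M$.
\begin{itemize}
\item[i)] If $1\neq f\in F$, then $C_M(f)$ is abelian, and it equals $C_M(f')$ for every non-trivial $f'\in C_F(f)$.
\item[ii)] If $g\in M$ is singular, then $g\notin F$ and $C_F(g)$ is not cyclic.
\end{itemize}
\end{lem}

\demo Write $C_F(f)=\langle f_0\rangle$. Since $F$ is normal and roots in $F$ are unique, an element of $M$ commuting with a non-trivial power of $f_0$ commutes with $f_0$. So $C_M(f)=C_M(f')=C_M(f_0)$. This group has cyclic quotient by the central subgroup $\langle f_0\rangle$, hence it is abelian. This proves (i), and shows that no element of $F$ is singular. If $C_F(g)$ is cyclic then $C_M(g)$ is metabelian, and (ii) follows. \qed

\begin{prop}\label{finite}
For every $\phi\in Aut(F_n)$, the list $\mathcal{T}(M_{\phi})$ is finite.
\end{prop}

\demo Put $M=M_{\phi}$ and $F=F_n$, and let $\chi\colon M\to\Z$ be an epimorphism with kernel $F$. If $n\leqslant 1$ there are no singular elements, so assume $n\geqslant 2$.

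Let $g$ be singular, so that $\chi(g)\neq 0$. The subgroups $C_F(g^{j!})$, $j\geqslant 1$, are fixed subgroups of automorphisms of $F$, and they form an ascending chain. By Theorem~\ref{known}~(i) and (ii), the chain stabilises at a finitely generated subgroup, which we call $\Per(g)$. It is not cyclic, and it equals $C_F(g^j)$ for every sufficiently divisible $j\neq 0$.

Given finitely many singular elements $g_i$, we can choose powers $h_i$ of them such that $\Per(g_i)=C_F(h_i)$ and all the $\chi(h_i)$ are equal. Then the $h_i$ induce automorphisms of $F$ in a single outer class. By Theorem~\ref{known}~(i), it follows that the subgroups $\Per(g)$, for $g$ singular, fall into at most $n-1$ conjugacy classes in $F$. By Theorem~\ref{known}~(iii), up to simultaneous conjugation there are then only finitely many pairs $(\Per(g),\Per(h))$ with non-trivial intersection.

Now let $A$ be a branched torus, and let $g,h\in A$ be singular with $\langle g,h\rangle\cong\Z^2$. Choose $i,j\neq 0$ with $\Per(g)=C_F(g^i)$, $\Per(h)=C_F(h^j)$ and $\chi(g^i)=\chi(h^j)$. Then $f=g^ih^{-j}$ is a non-trivial element of $A\cap F$. It belongs to $D=\Per(g)\cap\Per(h)$, and it commutes with every element of $D$. By Lemma~\ref{cent}~(i), $C_M(D)=C_M(f)$ is an abelian group containing $A$, so it equals $A$. Thus the pair $(\Per(g),\Per(h))$ determines $A$, and there are finitely many possibilities up to conjugacy. \qed

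\section{Trees and profinite completions}\label{back}

All our groups split over cyclic subgroups, and we shall locate their singular elements using the Bass--Serre tree (see~\cite{S}).

\begin{lem}\label{tree}
Let $G$ act on a tree without inversions and with cyclic edge stabilisers. Let $G_V$ denote the stabiliser of a vertex $V$.
\begin{itemize}
\item[i)] Every singular element of $G$ fixes a vertex.
\item[ii)] If $g\in G_V$ fixes no edge at $V$, then $C_G(g)\leqslant G_V$.
\item[iii)] Every branched torus of $G$ fixes exactly one vertex.
\item[iv)] A subgroup of $G_V$ is a torus of $G$ if and only if it is a torus of $G_V$. Two such subgroups are conjugate in $G$ if and only if they are conjugate in $G_V$.
\end{itemize}
\end{lem}

\demo If $g$ fixes no vertex, then $C_G(g)$ acts by translations on the axis of $g$, with cyclic kernel. So it is metabelian, which proves (i). In (ii), the fixed subtree of $g$ is $\{V\}$, and $C_G(g)$ preserves it.

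A non-cyclic subgroup fixes at most one vertex. So, if $B,B'\leqslant G_V$ are non-cyclic, every element conjugating $B$ to $B'$ lies in $G_V$. This gives (iv). Finally, a branched torus $A$ contains singular elements $g,h$ with $B=\langle g,h\rangle$ non-cyclic. They commute and each fixes a vertex, so they fix a common vertex $V$. Then $A\leqslant C_G(B)\leqslant G_V$, and (iii) follows. \qed

For the following facts see~\cite{RZ}. Two finitely generated groups have the same finite quotients if and only if their profinite completions are isomorphic. A homomorphism from $G$ to a profinite group extends uniquely to a continuous homomorphism defined on $\widehat{G}$.

In a profinite group, the power $g^{\kappa}$ is defined for every $\kappa\in\Zh$. Such powers are preserved by continuous homomorphisms, and they obey the usual rules. In particular, if $g$ and $h$ commute then so do all their powers, and $(gh)^{\kappa}=g^{\kappa}h^{\kappa}$. Lastly, reduction $\Zh^{\times}\to(\Z/p\Z)^{\times}$ is surjective for every integer $p\geqslant 2$. Hence, whenever $q$ and $q'$ are integers coprime to $p$, the equation
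\begin{equation}\label{unit}
\kappa q'=q+p\lambda
\end{equation}
has a solution with $\kappa\in\Zh^{\times}$ and $\lambda\in\Zh$.

\section{The free-by-cyclic case: proof of Theorem~\ref{main}}\label{fbc}

We start with two lemmas. The first rewrites our mapping tori in a way that hides the fibre.

\begin{lem}\label{pres}
For even $l\geqslant 4$, there are isomorphisms $M_{\alpha_l}\cong G(2l,1)$ and $M_{\beta_l}\cong G(2l,1-l)$ sending $t$ to $t$.
\end{lem}

\demo Note that $1-l$ is coprime to $2l$, because $l$ is even. Both automorphisms exchange $b$ and $c$, and send $a$ to $wa^{-1}$ for some $w\in\langle b,c\rangle$. In the presentation of the mapping torus, eliminate $c=t^{-1}bt$ and replace the generator $a$ by $x=ta$. The relation $t^{-1}ct=b$ becomes $[t^2,b]=1$, and the relation $t^{-1}at=wa^{-1}$ becomes $x^2=t^2w$.

For $\alpha_l$ put $v=b$, so that $w=v^{2l}$. For $\beta_l$ replace $b$ by $v=tb$. The first relation is then equivalent to $[t^2,v]=1$, and $cb=t^{-1}btb=t^{-2}v^2$. So $w=t^{-2l}v^{2l}$, as required. \qed

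For coprime integers $p\geqslant 2$ and $q$, let $A$ be free abelian with basis $u,v$, and put $s=u^qv^p$. We denote by $\Pi(p,q)$ the isomorphism class of the pair $\big(A,\,(\langle u\rangle\cup\langle s\rangle)\setminus\{1\}\big)$. The second lemma is the arithmetic familiar from lens spaces.

\begin{lem}\label{lens}
If $\Pi(p,q)=\Pi(p',q')$, then $p=p'$ and $q'\equiv\pm q^{\pm1}\pmod p$.
\end{lem}

\demo The elements of the distinguished subset which are not proper powers in $A$ are $u^{\pm1}$ and $s^{\pm1}$. So the pair determines $u$ and $s$, up to inverting and interchanging them. Now $p$ is the index of $\langle u,s\rangle$ in $A$. In $A/A^p$ the element $u$ has order $p$, and $s=u^q$. Inverting $u$ or $s$ changes the sign of $q$, and interchanging them inverts $q$ modulo $p$. \qed

For the rest of the section, fix $\phi\in Aut(F_r)$ and a tuple ${\bf p}=(p_1,\ldots,p_k)$ of integers $p_i\geqslant 2$, with $k\geqslant 1$. For every ${\bf q}=(q_1,\ldots,q_k)$ with $q_i$ coprime to $p_i$, let
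$$
G_{\bf q}=\langle M_{\phi},\,v_1,x_1,\ldots,v_k,x_k \mid [t^2,v_i]=1,\,\, x_i^2=t^{2q_i}v_i^{p_i}\,\,\,(i=1,\ldots,k)\rangle ,
$$
where $t$ is the stable letter of $M_{\phi}$. When $r=0$ and $k=1$, this is $G(p_1,q_1)$. We shall write $u=t^2$ and $s_i=u^{q_i}v_i^{p_i}$.

\medskip

\noindent{\it Proof of Theorem~\ref{main}.} Take $p_i=2l_i$. The mapping torus of $\psi=\phi*\psi_1*\cdots*\psi_k$ is obtained from the free product of $M_{\phi},M_{\psi_1},\ldots,M_{\psi_k}$ by identifying the stable letters. By Lemma~\ref{pres}, $M_{\psi}\cong G_{\bf q}$, where $q_i=1$ if $\psi_i=\alpha_{l_i}$, and $q_i=1-l_i$ if $\psi_i=\beta_{l_i}$. So part (i) follows from Proposition~\ref{twist} below.

Suppose that two of these groups, $G_{\bf q}$ and $G_{{\bf q}'}$, are isomorphic. Then the lists $\mathcal{T}(G_{\bf q})$ and $\mathcal{T}(G_{{\bf q}'})$ are equal, and they are finite by Proposition~\ref{finite}. By Proposition~\ref{list} below, they consist of a common part $\mathcal{T}_{\phi}$ together with the patterns $\Pi(p_i,q_i)$ and $\Pi(p_i,q_i')$, respectively. Cancel the common part. Since the $p_i$ are distinct, Lemma~\ref{lens} gives $q_i'\equiv\pm q_i^{\pm1}\pmod{2l_i}$ for every $i$. But $1-l\not\equiv\pm1\pmod{2l}$ when $l\geqslant 4$. Hence ${\bf q}={\bf q}'$, which proves (ii).

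For the last assertion, take $k=\lfloor n/3\rfloor$ and $r=n-3k$. \qed

\begin{prop}\label{twist}
Up to isomorphism, the profinite completion of $G_{\bf q}$ does not depend on ${\bf q}$.
\end{prop}

\demo Given ${\bf q}$ and ${\bf q}'$, use~(\ref{unit}) to choose $\kappa_i\in\Zh^{\times}$ and $\lambda_i\in\Zh$ with $\kappa_iq_i'=q_i+p_i\lambda_i$. Define $\Theta\colon G_{\bf q}\to\widehat{G_{{\bf q}'}}$ to be the natural map on $M_{\phi}$, and
$$
\begin{array}{rcl} v_i & \mapsto & u^{\lambda_i}v_i^{\kappa_i} \\ x_i & \mapsto & x_i^{\kappa_i}. \end{array}
$$
The image of $v_i$ commutes with $u$, and in $\widehat{G_{{\bf q}'}}$ we have
$$
u^{q_i}\big(u^{\lambda_i}v_i^{\kappa_i}\big)^{p_i}=u^{\kappa_iq_i'}v_i^{\kappa_ip_i}=\big(u^{q_i'}v_i^{p_i}\big)^{\kappa_i}=\big(x_i^{\kappa_i}\big)^2 .
$$
So $\Theta$ respects the relations, and it extends to a continuous homomorphism $\widehat{G_{\bf q}}\to\widehat{G_{{\bf q}'}}$.

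We also have $\kappa_i^{-1}q_i=q_i'+p_i(-\kappa_i^{-1}\lambda_i)$. The same construction therefore gives a continuous homomorphism in the opposite direction, with $v_i\mapsto u^{-\kappa_i^{-1}\lambda_i}v_i^{\kappa_i^{-1}}$ and $x_i\mapsto x_i^{\kappa_i^{-1}}$. Both compositions fix the image of $M_{\phi}$ pointwise, as well as every $v_i$ and $x_i$. These elements generate dense subgroups, so both compositions are the identity. \qed

\begin{prop}\label{list}
The elements $u$ and $s_i$ are singular in $G_{\bf q}$. The list $\mathcal{T}(G_{\bf q})$ consists of $\Pi(p_1,q_1),\ldots,\Pi(p_k,q_k)$ together with a list $\mathcal{T}_{\phi}$ which depends only on $\phi$, and which is empty if $r=0$.
\end{prop}

\demo The presentation exhibits $G=G_{\bf q}$ as the fundamental group of a tree of groups, with central vertex group $M_{\phi}$ and $k$ arms
$$
M_{\phi}\; *_{\langle u\rangle}\; A_i\; *_{\langle s_i\rangle}\; \langle x_i\rangle .
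$$
Here $A_i$ is free abelian with basis $u,v_i$, and the identifications are $u=t^2$ and $s_i=x_i^2$. Lemma~\ref{tree} applies to the Bass--Serre tree.

The subgroup generated by $t$ and $A_1$ is the amalgam $\langle t\rangle*_{\langle u\rangle}A_1$. It centralises $u$, and its quotient by $\langle u\rangle$ is $C_2*\Z$, so it contains a non-abelian free group. Hence every non-trivial power of $u$ is singular. Since $p_i$ and $q_i$ are coprime, $A_i/\langle s_i\rangle\cong\Z$. So the same argument, applied to $A_i*_{\langle s_i\rangle}\langle x_i\rangle$, shows that every non-trivial power of $s_i$ is singular.

By Lemma~\ref{tree}~(iii) and (iv), we can compute $\mathcal{T}(G)$ one vertex group at a time. The groups $\langle x_i\rangle$ contain no torus. The only torus in $A_i$ is $A_i$ itself. The stabilisers of the edges at that vertex are $\langle u\rangle$ and $\langle s_i\rangle$ so, by Lemma~\ref{tree}~(ii), an element of $A_i$ outside these two subgroups has centraliser $A_i$ and is not singular. Thus $A_i$ is branched, with pattern $\Pi(p_i,q_i)$.

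It remains to consider $M_{\phi}$. Let $1\neq g\in M_{\phi}$. If $g$ is conjugate in $M_{\phi}$ to a power of $t^2$, then it is singular in $G$. Otherwise $C_G(g)=C_{M_{\phi}}(g)$ by Lemma~\ref{tree}~(ii), so $g$ is singular in $G$ exactly when it is singular in $M_{\phi}$. Therefore the set of singular elements of $G$ lying in $M_{\phi}$ depends only on $\phi$. By Lemma~\ref{tree}~(iv), the same is true of the tori of $G$ lying in $M_{\phi}$, and of the conjugacy relation between them. So this vertex contributes a list $\mathcal{T}_{\phi}$ depending only on $\phi$. If $r=0$, then $M_{\phi}$ is cyclic and contains no torus. \qed

We finish the section by describing the fibres of $G(p,q)$, as needed in the introduction.

\begin{prop}\label{fibres}
The kernel $K$ of an epimorphism $\chi\colon G(p,q)\to\Z$ is a fibre if and only if $\chi(t)\neq 0$ and $\chi(x)\neq 0$. In that case, $K$ has rank $1+|\chi(t)|+|\chi(x)|$.
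\end{prop}

\demo The elements $t^2$ and $x^2$ are singular by Proposition~\ref{list}. By Lemma~\ref{cent}~(ii), neither of them lies in a fibre.

Conversely, suppose that $i=|\chi(t)|$ and $j=|\chi(x)|$ are non-zero. Let $K$ act on the Bass--Serre tree of $\langle t\rangle*_{\langle t^2\rangle}A*_{\langle x^2\rangle}\langle x\rangle$, where $A=\langle t^2,v\rangle$. The orbit of a vertex or edge with stabiliser $H$ breaks into $[\Z:\chi(H)]$ orbits under $K$. So the quotient graph of groups has $2i+2j$ edges, all with trivial group, $i+j$ vertices with trivial group, and finitely many vertices with infinite cyclic group. Hence $K$ is free of finite rank, and its Euler characteristic is $(i+j)-(2i+2j)=-(i+j)$. \qed

\section{The one-relator case: proof of Theorem~\ref{main2}}\label{onerel}

Fix $m\geqslant 3$, and put $P=\langle x,y\mid x^m=y^m\rangle$ and $s=x^m$. The element $s$ is central in $P$, and $P/\langle s\rangle=C_m*C_m$. For $q$ coprime to $m$, let $w_q=x^qy^{-q}\in P$. This element depends only on $q$ modulo $m$. Its image in $C_m*C_m$ is cyclically reduced of length 2, so $\langle s,w_q\rangle\cong\Z^2$. We have
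$$
L_{m,q}=P*_{\langle w_q\rangle=\langle z^2\rangle}\langle z\rangle .
$$
Let $\chi\colon L_{m,q}\to\Z$ send $x$ and $y$ to $1$, and $z$ to $0$. The relations show that every homomorphism $L_{m,q}\to\Z$ is a multiple of $\chi$. So, as in \cite[Theorem~2.4]{BMV}, isomorphisms between these groups preserve $\chi$ up to sign.

\begin{lem}\label{sing}
Let $L=L_{m,q}$. Every singular element of $L$ is conjugate into $P$. A non-trivial element of $P$ is singular in $L$ if and only if it is a power of $s$, or is conjugate in $P$ to a power of $w_q$. Moreover, $C_L(s)=P$.
\end{lem}

\demo We apply Lemma~\ref{tree} to the above amalgam. A singular element is conjugate into $P$ or into $\langle z\rangle$. The even powers of $z$ lie in $P$, and the odd ones have centraliser $\langle z\rangle$. This proves the first assertion.

The subgroup $\langle s,w_q\rangle*_{\langle w_q\rangle}\langle z\rangle$ centralises $w_q$ and maps onto $\Z*C_2$. So the non-trivial powers of $w_q$ are singular. Now suppose that $g\in P$ is not conjugate in $P$ to a power of $w_q$, so that $C_L(g)=C_P(g)$. This applies to every non-trivial power of $s$, because $\chi(s)\neq 0=\chi(w_q)$. The centraliser is then $P$, which contains a non-abelian free group since $m\geqslant 3$. If instead $g\notin\langle s\rangle$, then the image of $g$ in $C_m*C_m$ has cyclic centraliser. So $C_P(g)$ is abelian, and $g$ is not singular. \qed

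\noindent{\it Proof of Theorem~\ref{main2}.} Part (i) is Proposition~\ref{onerelator} below.

Let $q$ and $q'$ be coprime to $m$. By~(\ref{unit}), with the roles of $q$ and $q'$ exchanged, we can choose $\kappa\in\Zh^{\times}$ and $\lambda\in\Zh$ with $\kappa q=q'+m\lambda$. In $\widehat{L_{m,q'}}$ we have $(x^{\kappa})^m=s^{\kappa}=(y^{\kappa})^m$ and
$$
(x^{\kappa})^q(y^{\kappa})^{-q}=x^{q'}s^{\lambda}s^{-\lambda}y^{-q'}=z^2 .
$$
So $x\mapsto x^{\kappa}$, $y\mapsto y^{\kappa}$, $z\mapsto z$ defines a continuous homomorphism $\widehat{L_{m,q}}\to\widehat{L_{m,q'}}$. The same formulas with $\kappa^{-1}$ define its inverse. This proves (ii).

The group $L_{m,q}$ depends only on $q$ modulo $m$, and inverting $x$ and $y$ gives $L_{m,q}\cong L_{m,-q}$. Conversely, let $\Theta\colon L_{m,q}\to L_{m,q'}$ be an isomorphism, and let $\epsilon=\pm1$ be such that $\chi(g\Theta)=\epsilon\chi(g)$ for all $g$. The element $s\Theta$ is singular and $\chi(s\Theta)=\epsilon m$. By Lemma~\ref{sing}, it is conjugate to $s^{\epsilon}$. After composing $\Theta$ with an inner automorphism, we may assume $s\Theta=s^{\epsilon}$. Taking centralisers, we obtain $P\Theta=P$.

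Now $w_q\Theta$ is singular, lies in $P$, and is killed by $\chi$. By Lemma~\ref{sing}, it is conjugate in $P$ to $w_{q'}^{\,j}$ for some $j$. In the same way, $w_{q'}\Theta^{-1}$ is conjugate in $P$ to $w_q^{\,i}$ for some $i$. So $w_q$ is conjugate in $P$ to $w_q^{\,ij}$. Comparing cyclically reduced lengths in $C_m*C_m$, we get $j=\pm1$.

Finally, $\Theta$ induces an automorphism of $P/\langle s\rangle=C_m*C_m$. The images of $x$ and $y$ under it have finite order, so each is conjugate to a power of $x$ or of $y$. Since $\chi$ is well defined modulo $m$ on this quotient, the exponents are congruent to $\epsilon$. Hence $\Theta$ acts on the abelianisation $(\Z/m\Z)^2$ of $C_m*C_m$ as $\epsilon$ times a permutation matrix. It therefore sends the class $(q,-q)$ of $w_q$ to $\pm(q,-q)$. By the previous paragraph, this class is also sent to $\pm(q',-q')$. So $q'\equiv\pm q\pmod m$, which proves (iii). \qed

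The one-relator presentations below come from the non-standard presentations of the groups $\langle x,y\mid x^m=y^n\rangle$ studied by McCool and Pietrowski~\cite{MP} and by Collins~\cite{C}. The way of attaching $z$ was suggested by the tunnel number one satellite knots of Morimoto and Sakuma~\cite{MoS}.

\begin{prop}\label{onerelator}
The group $L_{m,q}$ has a presentation with two generators and one relator, and it is residually finite.
\end{prop}

\demo Map the free group on $S,Y$ onto the infinite cyclic group $\langle y\rangle$ by $S\mapsto y^m$, $Y\mapsto y^q$. Performing Euclid's algorithm on $m,q$ by Nielsen transformations, we obtain a basis $W,W'$ of this free group with $W\mapsto 1$ and $W'\mapsto y$. So $\langle S,Y\mid W(S,Y)\rangle$ is a presentation of $\langle y\rangle$ in which $S=y^m$ and $Y=y^q$. Substituting it in the definition of $L_{m,q}$,
$$
\begin{array}{rcl}
L_{m,q} & \cong & \langle x,z,S,Y \mid W(S,Y)=1,\,\, x^m=S,\,\, z^2=x^qY^{-1}\rangle \\[2pt]
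& \cong & \langle x,z \mid W(x^m,\,z^{-2}x^q)=1\rangle .
\end{array}
$$
(For $m=5$ we can take $W=Y^5S^{-1}$ when $q=1$, and $W=(SY^{-2})^2Y^{-1}$ when $q=2$. These give the presentations in the introduction, after inverting $z$ in the first.)

Let $F$ be the kernel of $\chi|_P$. It acts freely, with finite quotient, on the Bass--Serre tree of $P=\langle x\rangle*_{\langle s\rangle}\langle y\rangle$. So $F$ is free of finite rank, and $F\times\langle s\rangle$ has index $m$ in $P$. In particular, $P$ is residually finite. By M.~Hall's theorem~\cite{Ha}, finitely generated subgroups of $F$ are closed in its profinite topology. Since $w_q\in F$, it follows that $\langle w_q\rangle$ is closed in the profinite topology of $F\times\langle s\rangle$, and hence in that of $P$.

Consider the epimorphism $L_{m,q}\to C_2$ which kills $x$ and $y$. Its kernel is the amalgam of $P$ and $z^{-1}Pz$ over $\langle w_q\rangle$. As $z$ commutes with $w_q$, this is the double $D=P*_{\langle w_q\rangle}P$. Let $1\neq g\in D$. If $g\in\langle w_q\rangle$, choose a finite quotient $\overline{P}$ of $P$ in which $g$ survives. Otherwise, $g$ is an alternating product of elements of the two copies of $P\setminus\langle w_q\rangle$, and we choose $\overline{P}$ so that none of these finitely many elements maps into $\langle\overline{w}_q\rangle$. In both cases $g$ survives in $\overline{P}*_{\langle\overline{w}_q\rangle}\overline{P}$, which is virtually free and so residually finite. Thus $D$ is residually finite, and so is $L_{m,q}$, which contains $D$ with index 2. \qed

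\begin{thebibliography}{99}

\bibitem{AHLP} N. Andrew, P. Hillen, R. A. Lyman, C. Pfaff, A hyperbolic free-by-cyclic group determined by its finite quotients, preprint (2024).

\bibitem{Ba} G. Baumslag, Residually finite groups with the same finite images, \emph{Compositio Math.} {\bf 29} (1974), 249--252.

\bibitem{BH} M. Bestvina, M. Handel, Train tracks and automorphisms of free groups, \emph{Ann. of Math.} {\bf 135} (1992), 1--51.

\bibitem{BMV} O. Bogopolski, A. Martino, E. Ventura, The automorphism group of a free-by-cyclic group in rank 2, \emph{Comm. Algebra} {\bf 35} (2007), 1675--1690.

\bibitem{Br} M. R. Bridson, Chasing finite shadows of infinite groups through geometry, preprint (2025).

\bibitem{BP} M. R. Bridson, P. Piwek, Profinite rigidity for free-by-cyclic groups with centre, preprint (2024).

\bibitem{BR} M. R. Bridson, A. W. Reid, Profinite rigidity, fibering, and the figure-eight knot, in \emph{What's next? The mathematical legacy of William P. Thurston}, Ann. of Math. Stud. {\bf 205}, Princeton Univ. Press, 2020, 45--64.

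\bibitem{BRW} M. R. Bridson, A. W. Reid, H. Wilton, Profinite rigidity and surface bundles over the circle, \emph{Bull. London Math. Soc.} {\bf 49} (2017), 831--841.

\bibitem{C} D. J. Collins, Presentations of the amalgamated free product of two infinite cycles, \emph{Math. Ann.} {\bf 237} (1978), 233--241.

\bibitem{FH} M. Feighn, M. Handel, The recognition theorem for $Out(F_n)$, \emph{Groups Geom. Dyn.} {\bf 5} (2011), 39--106.

\bibitem{GJLL} D. Gaboriau, A. Jaeger, G. Levitt, M. Lustig, An index for counting fixed points of automorphisms of free groups, \emph{Duke Math. J.} {\bf 93} (1998), 425--452.

\bibitem{Ha} M. Hall, Jr., Coset representations in free groups, \emph{Trans. Amer. Math. Soc.} {\bf 67} (1949), 421--432.

\bibitem{He} J. Hempel, Some 3-manifold groups with the same finite quotients, arXiv:1409.3509.

\bibitem{HK} S. Hughes, M. Kudlinska, On profinite rigidity amongst free-by-cyclic groups I: the generic case, \emph{Proc. London Math. Soc.} {\bf 130} (2025).

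\bibitem{MP} J. McCool, A. Pietrowski, On free products with amalgamation of two infinite cyclic groups, \emph{J. Algebra} {\bf 18} (1971), 377--383.

\bibitem{MS} D. Moldavanski, N. Sibyakova, On the finite images of some one-relator groups, \emph{Proc. Amer. Math. Soc.} {\bf 123} (1995), 2017--2020.

\bibitem{MoS} K. Morimoto, M. Sakuma, On unknotting tunnels for knots, \emph{Math. Ann.} {\bf 289} (1991), 143--167.

\bibitem{N} W. D. Neumann, On intersections of finitely generated subgroups of free groups, in \emph{Groups---Canberra 1989}, Lecture Notes in Math. {\bf 1456}, Springer, 1990, 161--170.

\bibitem{RZ} L. Ribes, P. Zalesskii, \emph{Profinite groups}, 2nd ed., Springer, 2010.

\bibitem{S} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{T} M. Takahasi, Note on chain conditions in free groups, \emph{Osaka Math. J.} {\bf 3} (1951), 221--225.

\bibitem{W1} G. Wilkes, Profinite rigidity of graph manifolds and JSJ decompositions of 3-manifolds, \emph{J. Algebra} {\bf 502} (2018), 538--587.

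\bibitem{W2} G. Wilkes, Profinite rigidity of graph manifolds, II: knots and mapping classes, \emph{Israel J. Math.} {\bf 233} (2019), 351--378.

\end{thebibliography}

\end{document}
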